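\documentclass{amsart}

\usepackage[a4paper,left=1in,right=1in,top=1.3in,bottom=1.3in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bb}{\bullet}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
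\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\chr}{char}
\newcommand{\bBr}{\overline{\Br}}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title{On the graded center of $D(G)$ in positive degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a $p$-adic reductive group and let $D(G)$ be the derived category of its smooth representations over a field of characteristic $p$. In degree zero the center of $D(G)$ sees little more than the center of $G$. We determine the graded center in all degrees, as well as the Hochschild cohomology of the differential graded Hecke algebra, up to nilpotent elements and $p^{\text{th}}$ roots. The answer is stratified by the elementary abelian $p$-subgroups of $G$, and it can be large. For split groups over fields containing the $p^{\text{th}}$ roots of unity ($p$ odd, or $G=\GL_n$) we prove a Harish-Chandra isomorphism: after inverting one cohomology class the Bernstein center of the principal series reappears. For $\GL_n$ over any $p$-adic field we describe the spectrum of the center in terms of Galois representations.
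\end{abstract}

\maketitle

\section{Introduction}

Over the complex numbers, the Bernstein center of a $p$-adic reductive group $G$ is the ring of functions on the variety of supercuspidal supports. If $G$ is split, with maximal torus $T$ and Weyl group $W$, the principal series alone contribute the $W$-invariant functions on the space of characters of $T$.

Over a field $k$ of characteristic $p$ all of this seems to be lost. Write $\Mod(G)$ for the category of smooth representations on $k$-vector spaces and $\fZ(G)$ for its center. Ardakov and Schneider \cite{AS23} showed that $\fZ(G)$ is just the completed group algebra $\widehat{k[Z(G)]}$ of the center of the group. Schneider and Sorensen \cite{SS26} then turned to the derived category $D(G)$. Modulo locally nilpotent elements they computed the graded center of the subcategory of compact objects, and the degree zero part of the graded center of $D^b(G)$. Again only $Z(G)$ contributes. This leaves open the positive degrees of $Z^*(D^b(G))$ and $Z^*(D(G))$. It also leaves open the Hochschild cohomology $HH^*(\HH_U^\bb)$ of the differential graded Hecke algebra of \cite{Sch15}, which is the derived Bernstein center proper.

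In this article we compute all of these rings up to nilpotents and Frobenius, and we find that the Bernstein variety can reappear in positive degrees. Our hypotheses in this introduction are the following.
\begin{itemize}
\item $k$ is a field of characteristic $p$;
\item $G=\mathbf{G}(\fF)$ for a connected reductive group $\mathbf{G}$ over a finite extension $\fF/\Q_p$, or $G$ is a compact $p$-adic Lie group;
\item $U\subset G$ is a torsion-free pro-$p$ open subgroup.
\end{itemize}

Let $E\subset G$ be a finite elementary abelian $p$-subgroup, with centralizer $C_E$, normalizer $N_E$, and $W_E=N_E/C_E$. Let $S(E)$ be the quotient of $H^*(E,k)$ by its nilradical. This is the polynomial algebra over $k$ on $\hat{E}=\Hom(E,\F_p)$, and we let $e_E\in S(E)$ be the product of the nonzero elements of $\hat{E}$. For $A\subset E$ there is a Brauer homomorphism $\br_E:\fZ(C_A)\to\fZ(C_E)$. When the centralizers are connected, as for $\GL_n$, it is simply the inclusion $\widehat{k[Z(C_A)]}\subset\widehat{k[Z(C_E)]}$. We define a graded ring
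\begin{equation}\label{defB}
\fB(G):=\Big\{(z_E)\in\Big(\prod_E S(E)\otimes\fZ(C_E)\Big)^G:\ (\res^E_A\otimes1)(z_E)=(1\otimes\br_E)(z_A)\text{ for all }A\subset E\Big\}.
\end{equation}
A homomorphism of graded-commutative $k$-algebras is a \emph{uniform $F$-isomorphism} if its kernel is a nilpotent ideal and its image contains the $q^{\text{th}}$ powers of all homogeneous elements, for one fixed power $q$ of $p$. It then induces an isomorphism on the perfections $R_{\text{perf}}:=\varinjlim_{x\mapsto x^p}R_{\text{nil}}$ of the nilreductions, and a homeomorphism on spectra.

Our first result combines Theorem \ref{main} and Corollary \ref{strata}.

\begin{thm}\label{introA}
Let $\cD$ be one of $D^b(G)$, $D^+(G)$, $D(G)$.
\begin{itemize}
\item[(1)] There is a uniform $F$-isomorphism $\Br:HH^*(\HH_U^\bb)\to\fB(G)$.
\item[(2)] There is a canonical isomorphism $Z^*(\cD)_{\text{perf}}\simeq\fB(G)_{\text{perf}}$.
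\item[(3)] The common spectrum of these rings is the disjoint union, over the conjugacy classes of $E$, of locally closed strata $\Spec\big(S(E)[e_E^{-1}]\otimes\fZ(C_E)\big)/W_E$.
\end{itemize}
\end{thm}

The stratum of $E=1$ is the one seen in \cite{AS23} and \cite{SS26}, and it is the only one if $G$ has no element of order $p$. In general the others can be as large as the whole space of characters of a maximal torus. On the open strata, which belong to the maximal $E$, we obtain an exact answer, nilpotents included (Theorems \ref{green} and \ref{HC}). The main case is the following analogue of the Harish-Chandra isomorphism.

\begin{thm}\label{introB}
Suppose $\mathbf{G}$ is split and $\fF$ contains the $p^{\text{th}}$ roots of unity. If $p=2$ assume $\mathbf{G}=\GL_n$. Then there is a non-nilpotent class $\Delta\in H^*(G,k)$ with the following properties.
\begin{itemize}
\item[(1)] There is an isomorphism of graded $k$-algebras
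$$
HH^*(\HH_U^\bb)[\Delta^{-1}]\overset{\sim}{\longrightarrow}\big(H^*(T,k)[\Delta^{-1}]\otimes\widehat{k[T]}\big)^W.
$$
\item[(2)] For all $V,V'$ in $D(G)$, restriction gives $\Ext_G^*(V,V')[\Delta^{-1}]\overset{\sim}{\longrightarrow}\Ext_T^*(V,V')[\Delta^{-1}]^W$.
\end{itemize}
\end{thm}

In this situation the graded center separates the principal series $\Ind_B^G(\chi)$ according to the $W$-orbit of $\chi$, as the classical Bernstein center does; see Example \ref{princ}.

For $\GL_n$, over an arbitrary $\fF$, the strata fit together into a space of Galois-theoretic data. Let $\omega$ be the mod $p$ cyclotomic character of the Weil group $\WW_\fF$. Consider pairs $(\rho,\xi)$, where $\rho:\WW_\fF\to\GL_n(k)$ is smooth and $\xi\in\Hom_{\WW_\fF}(\rho,\rho\otimes\omega)\subset M_n(k)$. Each generalized eigenspace of $\xi$ is a representation of its stabilizer in $\WW_\fF$. We call two pairs equivalent if these representations have the same dimension and the same determinant, eigenvalue by eigenvalue.

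\begin{thm}\label{introC}
Let $G=\GL_n(\fF)$, let $k$ be algebraically closed, and fix a primitive $p^{\text{th}}$ root of unity in $\overline{\fF}$. Then the $k$-points of the spectrum in Theorem \ref{introA} are naturally in bijection with the equivalence classes of pairs $(\rho,\xi)$.
\end{thm}

By local duality $\xi$ is a linear form on $H^2(\fF,\operatorname{ad}\rho)$. So the pairs $(\rho,\xi)$ are the points of the space of singularities, in the sense of \cite{AG15}, of the moduli of Galois representations. Functions on that space are the natural source of cohomology operators on coherent sheaves. Theorem \ref{introC} is thus in line with the categorical conjecture of \cite{EGH25}, although we do not construct the functor predicted there. We should also say that we do not determine the nilradical of the center away from the open strata, and that we do not treat local fields of characteristic $p$.

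The idea of the proof is the following. The center is small in degree zero because an infinite conjugacy class has no invariant measure with values in $k$. However, $G/C_E$ does carry an invariant measure in cohomological degree $\dim G/C_E$. At a fixed point of $E$ this measure has a nonzero Euler class, and so the resulting orbital integrals can be evaluated by a fixed point formula in the style of \cite{AB84}. This produces the central elements (Section \ref{source}). To see that there are no others we show that every object of $D(G)$ is built, in a bounded number of steps, from representations induced from the finite subgroups $E$ (Section \ref{nilpotence}).

The model for Theorem \ref{introA} is Quillen's stratification \cite{Qui71}. For finite groups the analogue for Hochschild cohomology is due to Pakianathan and Witherspoon \cite{PW06}, and the reduction to centralizers in Theorem \ref{introB}(2) has a precursor in \cite{Ben94}. Brauer homomorphisms for Hecke algebras come from Treumann and Venkatesh \cite{TV16}, and Venkatesh \cite{Ven19} proved a derived Satake isomorphism by restricting to a torus. There the characteristic of the coefficients is different from the residue characteristic. In our case no open subgroup is cohomologically trivial, and the centralizers are not open, so the usual transfer is not available.

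\section{Some preliminary remarks}

\subsection{Conventions}

All groups are second countable $p$-adic Lie groups, and tensor products are over $k$. The letters $E$ and $A$ denote finite elementary abelian $p$-subgroups. A $G$-space is a second countable locally profinite space $Y$ with a continuous action, and $\CC(Y)$ is the space of locally constant, compactly supported functions $Y\to k$. For $H$ compact we put $\X_H=\CC(G/H)$. We write $\Ext_G^*(V,V')=\bigoplus_i\Hom_{D(G)}(V,\Sigma^iV')$ and call its homogeneous elements graded morphisms. The ring $H^*(G)=\Ext_G^*(k,k)$ acts on $D(G)$ through the tensor product. When $p=2$ every degree counts as even. As usual $Z^i(\cD)$ consists of the natural transformations $\text{Id}\to\Sigma^i$ which commute with $\Sigma$ up to the sign $(-1)^i$. It will not matter whether these form a set.

For a closed subgroup $H\subset G$ the map $G\to G/H$ has a continuous section. Hence compact induction $\ind_H^G$ is exact. It is transitive, commutes with direct sums, and satisfies the projection formula $\ind_H^G(M\otimes V)\simeq\ind_H^G(M)\otimes V$ for $V$ in $D(G)$. In particular $\ind_H^G(V)=\CC(G/H)\otimes V$. Evaluation at $x=gH$ is a morphism $\ev_x:\CC(G/H)\otimes V\to V$ in $D(gHg^{-1})$, and its naturality says that
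\begin{equation}\label{fiber}
\ev_x\circ\ind_H^G(\phi)={}^g\phi\circ\ev_x\qquad\text{for }\phi\in\Ext_H^*(V,V').
\end{equation}

We will use the following d\'evissage several times (cf. \cite[Sect.~3.3]{SS26}). Given two composable morphisms of exact triangles, or of three-term exact sequences, suppose the first is zero on the right-hand terms and the second is zero on the left-hand terms. Then their composite is zero on the middle terms.

\begin{defn}
We say $G$ has \emph{finite type} if it acts on a simplicial complex $\BB$, with compact open stabilizers and finitely many orbits of simplices, such that $\BB^E$ is contractible for every $E$, including $E=1$.
\end{defn}

We always pass to the barycentric subdivision, so that the vertices of each simplex are ordered in a $G$-invariant way.

\begin{lem}\label{ft}
Compact $p$-adic Lie groups and $p$-adic reductive groups have finite type. If $G$ has finite type then so do $G\times G$ and all $C_E$, and there are only finitely many conjugacy classes of subgroups $E$.
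\end{lem}

\begin{proof}
For compact groups take a point. For reductive groups take a triangulation of the extended Bruhat--Tits building, in which the fixed set of a finite group is nonempty and convex.

A compact $p$-adic Lie group $K$ has finitely many conjugacy classes of finite $p$-subgroups, by \cite[Thm.~4.23]{DDMS} applied to a Sylow subgroup. Since every $E$ fixes a vertex of $\BB$, the last assertion follows. There are also only finitely many $K$-conjugacy classes of homomorphisms $E\to K$. For $K$ open this implies that $C_E$ has finitely many orbits on $(G/K)^E$. So $C_E$ acts on $\BB^E$ as required, since $(\BB^E)^A=\BB^{AE}$. For $G\times G$ use $\BB\times\BB$.
\end{proof}

\emph{From now on $G$ has finite type.}

\subsection{Results we quote}\label{quote}

\begin{itemize}
\item[(a)] (Carlson \cite{Car00}.) If $H$ is finite, $k$ is a direct summand of a $k[H]$-module having a finite filtration whose graded pieces are induced from elementary abelian $p$-subgroups.
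\item[(b)] (Quillen \cite[Sect.~13]{Qui71}; see also \cite{MS04}.) For a compact $p$-adic Lie group $K$, the kernel of $H^*(K)\to\varprojlim_{A\subset K}S(A)$ consists of nilpotent elements, and every element of the target has a $p^m$-th power in the image for some $m$. The limit is over inclusions and conjugations.
\item[(c)] (Lazard \cite{Laz65}, Serre \cite{Ser65}.) A torsion-free pro-$p$ Lie group $U$ of dimension $d$ is a Poincar\'e group of dimension $d$. Thus $k$ has a finite resolution by finite sums of copies of $\CC(U)$, and the composition pairing into $H^d(U)\simeq k$ identifies $\Ext_U^i(V,k)$ with the dual of $H^{d-i}(U,V)$. This duality extends from $V=k$ to all of $D(U)$, because $k$ is a compact generator \cite{Sch15} and both sides turn sums into products.
\item[(d)] (\cite[Prop.~3.1, Cor.~3.2, Thm.~1.1, Thm.~6.13]{AS23}.) For a locally profinite group $H$, let $\Lambda(H)$ be the ring of endomorphisms of $\CC(H)$ commuting with right translations. It is the endomorphism ring of the forgetful functor on $\Mod(H)$, so its center is $\fZ(H)=\End_{H\times H}(\CC(H))$. If $H$ is the group of $\fF$-points of a connected algebraic group then $\fZ(H)=\widehat{k[Z(H)]}$.
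\item[(e)] (\cite{SS23}.) The tensor product on $D(H)$ has an internal Hom, compatible with restriction to open subgroups. The dual $\DD V=R\underline{\Hom}(V,k)$ satisfies $H^i(H,\DD V)=\Ext^i_H(V,k)$, and $h^i(\DD V)=\varinjlim_U\Ext_U^i(V,k)$ with $U$ running over the compact open subgroups.
\end{itemize}

\subsection{Hochschild cohomology}

Let $G\times G$ act on $G$ by $(g,h)x=gxh^{-1}$, and put
$$
HH^*(G):=\Ext^*_{G\times G}(\CC(G),\CC(G)).
$$
Recall that $\HH_U^\bb=\End^\bb(\II^\bb)^{\text{op}}$ for an injective resolution $\X_U\to\II^\bb$.

\begin{lem}\label{hoch}
If $U$ is a torsion-free pro-$p$ open subgroup then $HH^*(G)\simeq HH^*(\HH_U^\bb)$ as graded algebras.
\end{lem}

\begin{proof}
Write $\HH=\HH_U^\bb$. By \cite{Sch15}, $\II^\bb\boxtimes\II^\bb\simeq\X_{U\times U}$ is a compact generator of $D(G\times G)$. By the K\"unneth formula $\HH\otimes\HH$ computes its derived endomorphisms, so $D(G\times G)\simeq D(\HH\otimes\HH)$. Let $M$ correspond to $\CC(G)$. Since $\CC(G)$ is acyclic for either copy of $U$, we have $h^*(M)=H^*(U\times U,\CC(G))=H^*(U,\X_U)$ in two ways. Hence $h^*(M)$ is free on the class of $\chr_U$ over either copy of $h^*(\HH)$. The functor $-\otimes^L_\HH M$, from $\HH$-bimodules to $\HH\otimes\HH$-modules, therefore takes the free bimodule of rank one to a free module of rank one, bijectively on graded endomorphisms. So it is an equivalence of derived categories. It takes $\HH$ to $M$.
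\end{proof}

\section{General results on nilpotence}\label{nilpotence}

\subsection{Generation by elementary abelian subgroups}

The next result extends Carlson's theorem. The proof uses Serre's tensor induction trick from \cite{Ser71}; see \cite{Sym07} for related permutation resolutions over profinite groups, and \cite{Mat17} for the general formalism.

\begin{thm}\label{gen}
The trivial representation lies in the thick subcategory $\mathcal{T}_G\subset D(G)$ generated by the representations $\ind_E^G(M)$ with $M\in\Mod(E)$.
\end{thm}

\begin{proof}
By the projection formula $\mathcal{T}_G$ is stable under tensoring with a representation, and $\ind_H^G$ takes $\mathcal{T}_H$ into $\mathcal{T}_G$. In particular, by \ref{quote}(a), every representation induced from a finite subgroup lies in $\mathcal{T}_G$.

The chain complex of $\BB$ is a finite resolution of $k$ by finite sums of representations $\X_K$ with $K$ compact open. Each $\X_K$ is a summand of $\X_{K'}$ for a Sylow pro-$p$ subgroup $K'\subset K$. So we may assume $G$ is pro-$p$.

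Choose a torsion-free open normal subgroup $U$, and a finite resolution $k\to I^\bb$ in $\Mod(U)$ by finite sums of copies of $\CC(U)$. The tensor induced complex $\bigotimes_{gU\in G/U}gI^\bb$ is a finite resolution of $k$ in $\Mod(G)$. Each of its terms $M$ is a $G$-equivariant module over the algebra $\CC(Y)$, where $Y=\prod_{gU\in G/U}gU$. The group $U$ acts freely on $Y$, so all stabilizers are finite. We show that any such $M$ lies in $\mathcal{T}_G$.

Let $F_1,\ldots,F_m$ represent the conjugacy classes of finite subgroups, listed by non-increasing order, and let $Y_j=\bigcup_{i\leq j}GY^{F_i}$. This is a closed subset, and $Z=Y_j\setminus Y_{j-1}$ consists of the points whose stabilizer is conjugate to $F=F_j$. With $N$ the normalizer of $F$, the map $G\times^NZ^F\to Z$ is a proper continuous bijection, hence a homeomorphism. The profinite group $N/F$ acts freely on $Z^F$, which is a disjoint union of $N$-stable compact open subsets. A free action on a profinite space has a continuous section \cite[Lem.~5.6.5]{RZ10}, so there is an equivariant map $Z^F\to N/F$. We obtain a continuous $G$-map $Z\to G/F$.

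Filter $M$ by the submodules $M_j=\CC(Y\setminus Y_j)M$. The quotient $M'=M_{j-1}/M_j$ is a non-degenerate $\CC(Z)$-module, hence an equivariant $\CC(G/F)$-module. The unit and the action map exhibit $M'$ as a summand of $\CC(G/F)\otimes M'=\ind_F^G(M')$, which lies in $\mathcal{T}_G$.
\end{proof}

\begin{cor}\label{ghost}
There is an integer $n$, depending only on $G$, with the following properties.
\begin{itemize}
\item[(a)] A composite of $n$ graded morphisms in $D(G)$, each of which restricts to zero in every $D(E)$, is zero.
\item[(b)] Let $\cD$ be one of $D^b(G)$, $D^+(G)$, $D(G)$. The ideal of elements of $Z^*(\cD)$ vanishing on every $\X_E$ has $n^{\text{th}}$ power zero.
\end{itemize}
\end{cor}

\begin{proof}
By Theorem \ref{gen}, $k$ is a summand of an iterated extension of $l$ shifted representations $\ind_E^G(M)$, for some $l$. If $\phi$ restricts to zero on $E$ then $\ind_E^G(M)\otimes\phi=\ind_E^G(M\otimes\phi)=0$. So (a) follows by d\'evissage.

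Any $V\in\cD$ is a summand of an iterated extension of $l$ shifts of objects $\ind_E^G(M\otimes V)$. Represent $V$ by a complex which is bounded in the same way as $\cD$, and filter $M\otimes V$ by the powers of the augmentation ideal of $k[E]$. There are at most $|E|$ graded pieces. They have trivial action, so they are direct sums of shifts of $k$. Hence $V$ is built inside $\cD$, in a bounded number of steps, from direct sums of shifts of the $\X_E$. Now (b) follows by d\'evissage too.
\end{proof}

\subsection{Fixed points}

Let $E$ have rank $r$. We also view $S(E)$ as a subring of $H^*(E)$, generated by $\hat{E}$ in degree one if $p=2$ and by the Bocksteins of $\hat{E}$ in degree two otherwise. The element $e_E$ is invariant under $\operatorname{Aut}(E)$, is not a zero-divisor, and restricts to zero on proper subgroups. Conversely, if $R$ is a commutative $k$-algebra and $y\in S(E)\otimes R$ restricts to zero on all proper subgroups, then $y$ is divisible by every nonzero element of $\hat{E}$, and therefore
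\begin{equation}\label{divis}
y^p\in e_ES(E)\otimes R.
\end{equation}

\begin{lem}\label{smith}
Let $Y$ be an $E$-space and $Q=\CC(Y\setminus Y^E)$. The sequence $0\to Q\to\CC(Y)\to\CC(Y^E)\to0$ splits in $\Mod(E)$. Moreover $Q$ has a filtration of length at most $r$ whose graded pieces are sums of representations induced from proper subgroups. In particular $e_E^r$ acts as zero on $Q$.
\end{lem}

\begin{proof}
A compact open subset of $Y^E$ is the trace of an $E$-stable compact open subset of $Y$. So $\CC(Y)^E\to\CC(Y^E)$ is onto, which gives the splitting. Filter $Y\setminus Y^E$ by the order of the stabilizer. The locus with stabilizer $A$ is a free $E/A$-space, so it has an open and closed fundamental domain, and its space of functions is induced from $A$.
\end{proof}

Let $\phi\in\Ext_E^i(\CC(Y),\CC(Y'))$. By Lemma \ref{smith} it has a component in
$$
\Ext^i_E(\CC(Y^E),\CC(Y'^E))=H^i(E)\otimes\Hom_k(\CC(Y^E),\CC(Y'^E)).
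$$
These groups have no $e_E$-torsion, so a graded morphism between trivial representations is zero if it factors through some $Q$. Therefore the component does not depend on the splittings, and it is compatible with composition. We denote its image in $S(E)\otimes\Hom_k(\CC(Y^E),\CC(Y'^E))$ by $\Psi_E(\phi)$. This is a graded form of the classical Brauer construction. Explicitly, for $f\in\CC(Y)^E$, it sends $f|_{Y^E}$ to the image of $\phi\circ f\in H^i(E,\CC(Y'))$ in $S(E)\otimes\CC(Y'^E)$. This formula gives the following properties.
\begin{itemize}
\item[($\Psi$1)] $\Psi_E$ is compatible with tensor products. For $Y=Y'$ a point it is the projection $H^*(E)\to S(E)$. It takes pullback along a proper $E$-map to pullback on the fixed points.
\item[($\Psi$2)] If $Y,Y'$ are $G$-spaces and $\phi$ comes from $D(G)$, then $\Psi_{gEg^{-1}}(\phi)={}^g\Psi_E(\phi)$.
\item[($\Psi$3)] For $A\subset E$ we have $(\res^E_A\otimes1)\Psi_E(\phi)=(1\otimes\Psi_E)\Psi_A(\phi)$.
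\end{itemize}
In ($\Psi$3) the coefficients of $\Psi_A(\phi)$ are $E$-equivariant by ($\Psi$2), so that $\Psi_E$ can be applied to them in degree zero. Both sides send $f|_{Y^E}$ to the image of $\phi\circ f$ in $S(A)\otimes\CC(Y'^E)$.

\begin{prop}\label{nilp}
There is an $n$, depending only on $G$, such that for every $G$-space $Y$ the ideal $J=\bigcap_E\ker(\Psi_E)$ of $\Ext_G^*(\CC(Y),\CC(Y))$ satisfies $J^n=0$.
\end{prop}

\begin{proof}
By Corollary \ref{ghost}(a) we may assume $G=E$. We use induction on the rank $r$, the case $r=0$ being clear. So some power $J^m$ restricts to zero on all proper subgroups. By Frobenius reciprocity $J^m$ kills every graded morphism to $\CC(Y)$ whose source is induced from a proper subgroup. By Lemma \ref{smith} and d\'evissage, $J^{mr}$ kills every graded morphism $Q\to\CC(Y)$.

The nilradical of $H^*(E)$ has $(r+1)^{\text{st}}$ power zero. Hence an element of $J^{r+1}$ has component zero from $\CC(Y^E)$ to itself, and so it is a sum of graded morphisms factoring through $Q$. We conclude that $J^{mr}J^{r+1}=0$.
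\end{proof}

\subsection{Brauer homomorphisms}

The diagonal subgroup $\diag E\subset G\times G$ has fixed set $C_E$ in $G$, and it is centralized by $C_E\times C_E$. By ($\Psi$2) and \ref{quote}(d) we get a homomorphism of graded algebras
$$
\Br_E:=\Psi_{\diag E}:HH^*(G)\longrightarrow S(E)\otimes\fZ(C_E).
$$
For $A\subset E$, the same construction for the group $C_A$, in degree zero, defines the map $\br_E:\fZ(C_A)\to\fZ(C_E)$ in (\ref{defB}).

\begin{prop}\label{BrHH}
The $\Br_E$ define a homomorphism $\Br:HH^*(G)\to\fB(G)$ with nilpotent kernel.
\end{prop}

\begin{proof}
The image lies in $\fB(G)$ by ($\Psi$2) and ($\Psi$3). An elementary abelian subgroup of $G\times G$ which has a fixed point in $G$ is conjugate to some $\diag E$. So Proposition \ref{nilp} for $G\times G$ shows that the kernel is nilpotent.
\end{proof}

For the graded center we use the objects $\X_E$. Here $(G/E)^E=N_E/E$, which is the disjoint union of the open subsets $wC_E/E$ with $w\in W_E$. Let $t\in Z^*(\cD)$, with $\cD$ as in Corollary \ref{ghost}. For $s\in S(E)\subset H^*(E)$ the morphism $t_{\X_E}$ commutes with $\ind_E^G(s)$, and by (\ref{fiber}) the operator $\Psi_E(\ind_E^G(s))$ is multiplication by ${}^ws$ on $\CC(wC_E/E)$. As $W_E$ acts faithfully on the domain $S(E)$, it follows that $\Psi_E(t_{\X_E})$ preserves each $\CC(wC_E/E)$. It commutes with right translations by $N_E$ by naturality, and with left translations by $C_E$ by ($\Psi$2). So it is determined by its restriction to $\CC(C_E/E)$, and this restriction defines a homomorphism
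$$
\bBr_E:Z^*(\cD)\longrightarrow S(E)\otimes\fZ(C_E/E).
$$
Combining left and right translations we see that $\bBr_{gEg^{-1}}(t)={}^g\bBr_E(t)$.

\begin{prop}\label{BrZ}
The ideal $\bigcap_E\ker(\bBr_E)$ of $Z^*(\cD)$ is nilpotent. If $A\subset E$ and $\bBr_A(t)=0$, then $(\res^E_A\otimes1)\bBr_E(t)=0$.
\end{prop}

\begin{proof}
We claim that $\bBr_A(t)=0$ implies $\Psi_A(t_{\X_E})=0$ for every $E$. A point $y\in(G/E)^A$ defines a finite covering $G/A\to G/E$, and hence a pullback $u_y:\X_E\to\X_A$. We have
$$
\Psi_A(u_y)\Psi_A(t_{\X_E})=\Psi_A(t_{\X_A})\Psi_A(u_y)=0.
$$
The maps $\Psi_A(u_y)$ are jointly injective by ($\Psi$1), which proves the claim. The first assertion now follows from Proposition \ref{nilp} and Corollary \ref{ghost}(b), and the second from ($\Psi$3).
\end{proof}

The difference between $C_E$ and $C_E/E$ is harmless.

\begin{lem}\label{modE}
Restriction from $\CC(C_E)$ to $\CC(C_E/E)$ gives a uniform $F$-isomorphism
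$$
\pi:(S(E)\otimes\fZ(C_E))^{W_E}\longrightarrow(S(E)\otimes\fZ(C_E/E))^{W_E}.
$$
\end{lem}

\begin{proof}
Write $C=C_E$ and $\Lambda=\Lambda(C)$. Let $I\subset k[E]$ be the augmentation ideal and $q=|E|$, so that $I^q=0$. Evaluation on the functions $\chr_U$ identifies $\Lambda$ with $\varprojlim_Uk[C/U]$. For $U$ in a cofinal sequence of torsion-free subgroups this is a limit of free $k[E]$-modules along surjections, so it is a product of free modules. Hence $\Lambda/I\Lambda=\varprojlim_Uk[C/UE]=\Lambda(C/E)$. Since $I$ is central, the kernel of $\fZ(C)\to\fZ(C/E)$ has $q^{\text{th}}$ power zero.

If $\lambda\in\Lambda$ lifts an element of $\fZ(C/E)$ then $\operatorname{ad}(\lambda)$ maps $\Lambda$ into $I\Lambda$. So $\operatorname{ad}(\lambda^q)=\operatorname{ad}(\lambda)^q=0$, that is $\lambda^q\in\fZ(C)$. Thus for $\bar{y}$ in the target of $\pi$, the power $\bar{y}^q$ lifts to some $y\in S(E)\otimes\fZ(C)$. Finally $({}^wy-y)^q=0$ for $w\in W_E$, so $y^q$ is invariant.
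\end{proof}

\section{Conjugacy classes as a source of central elements}\label{source}

In this section we fix $E$ and abbreviate $C=C_E$, $N=N_E$, $W=W_E$, $e=e_E$. The space $X=G/C$ is the conjugacy class of the embedding $E\to G$. We let $b$ be its dimension and $x_0$ its base point, and we view $W=N/C$ as a subset of $X^E$.

\begin{lem}\label{isol}
The points of $W$ are isolated in $X^E$.
\end{lem}

\begin{proof}
It suffices to treat $x_0$. The Lie algebra of $C$ is $\mathfrak{g}^E$. If $\mathfrak{m}$ is an $E$-stable complement, then $v\mapsto\exp(v)x_0$ identifies a neighborhood of $0\in\mathfrak{m}$ with a neighborhood of $x_0$, equivariantly for $E$. But $\mathfrak{m}^E=0$.
\end{proof}

\subsection{An invariant measure in degree $b$}

Classes like the one below also arise from Poincar\'e duality for classifying stacks \cite{HM24}. We give a direct construction, since we need to control the class at the fixed points.

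\begin{prop}\label{measure}
There is a class $\epsilon\in\Ext_G^b(\CC(X),k)$ such that $u:=\Psi_E(\epsilon)(\chr_{x_0})\in S(E)$ divides a power of $e$. In particular $b$ is even.
\end{prop}

\begin{proof}
Throughout, $U$ and $U'$ are torsion-free pro-$p$ open subgroups, and $d=\dim G$.

\emph{Step 1.} Let $O=Ux$ be an orbit in $X$. By \ref{quote}(c) and Shapiro's lemma, $\Ext_U^i(\CC(O),k)$ is dual to $H^{d-i}(U,\CC(O))=H^{d-i}(U_x)$, compatibly with the cup product action of this ring. The stabilizer $U_x$ is a Poincar\'e group of dimension $d-b$. Hence $\Ext_U^*(\CC(O),k)$ is free of rank one over $H^*(U,\CC(O))$, on a generator of degree $b$.

\emph{Step 2.} Let $H\subset G$ be an open subgroup and $\Omega\subset X$ an $H$-stable open subset. For $U\subset H$ the space $\CC(\Omega)$ is a direct sum of spaces $\CC(O)$. By Step 1 and \ref{quote}(e), $\DD\CC(\Omega)$ has no cohomology below degree $b$. Therefore
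\begin{equation}\label{lowest}
\Ext_H^b(\CC(\Omega),k)=\big({\varinjlim}_U\Ext_U^b(\CC(\Omega),k)\big)^H.
\end{equation}
In particular restriction to an open subgroup is injective in degree $b$. Suppose $U'$ is normal in $U$. A nonzero element of the line $\Ext^b_U(\CC(Ux),k)$ restricts to a nonzero $U$-invariant element of a sum of lines indexed by the $U'$-orbits in $Ux$. As $U$ permutes these orbits transitively, every component is nonzero. It follows that
$$
L_x:={\varinjlim}_U\Ext_U^b(\CC(Ux),k)
$$
is a line, and that each term of the colimit maps onto it. Transport of structure gives maps $g:L_x\to L_{gx}$. Decomposing $\Omega$ into orbits we find $\Ext_U^b(\CC(\Omega),k)=(\prod_{x\in\Omega}L_x)^U$, and so by (\ref{lowest})
\begin{equation}\label{sections}
\Ext_H^b(\CC(\Omega),k)=\Big(\prod_{x\in\Omega}L_x\Big)^H.
\end{equation}

\emph{Step 3.} By Lemma \ref{isol} we can choose $U$ normalized by $E$ and so small that $x_0$ is the only fixed point of $E$ in $O=Ux_0$. Put $H=U\rtimes E$. The stabilizer $U_{x_0}\times E$ acts on the line $L_{x_0}$ through the $p$-group $E$, hence trivially. So by (\ref{sections}) each $s\in L_{x_0}$ defines a class $\epsilon_s\in\Ext_H^b(\CC(O),k)$. We put $\eu(s)=\Psi_E(\epsilon_s)\in S(E)$. This does not change when we shrink $U$, so $\eu:L_{x_0}\to S(E)$ is $N$-equivariant. We claim that $\eu(s)$ divides a power of $e$ if $s\neq0$.

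Multiplication of functions followed by $\epsilon_s$ is adjoint to a morphism $\CC(O)\to\Sigma^b\DD\CC(O)$ in $D^+(H)$. By Step 1 it induces an isomorphism on $H^*(U,-)$, and since $U$ is pro-$p$ it is an isomorphism. Consequently every element of $\Ext_H^*(\CC(O),k)$ has the form $\epsilon_s\circ\mu$, where $\mu$ is the cup product with a class in $H^*(H,\CC(O))$.

Every finite subgroup of $H$ embeds in $H/U$, so $E$ is maximal in $H$. By \ref{quote}(b) there is an even class $\theta\in H^*(H)$ which restricts to a positive power of $e$ on $E$, and to zero on each $A\subset H$ that is not $H$-conjugate to $E$. Let $\iota:k\to\CC(O)$ be the inclusion of the constants. As a representation of $E$ its cokernel is $\CC(O\setminus\{x_0\})$. By Lemma \ref{smith} and Corollary \ref{ghost}(a), some power $\theta^m$ acts as zero on this cokernel in $D(H)$. The long exact sequence for $\Ext_H^*(-,k)$ then shows that $\theta^m$ factors through $\iota$. So $\theta^m=\epsilon_s\circ\mu\circ\iota$, and the claim follows by applying $\Psi_E$.

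\emph{Step 4.} In particular $\eu$ is injective. Since $C$ acts trivially on $S(E)$, it acts trivially on $L_{x_0}$. By (\ref{sections}), a nonzero $s$ therefore extends to a class $\epsilon\in\Ext_G^b(\CC(X),k)$, and for this class $u=\eu(s)$.
\end{proof}

\subsection{A cut-off class}

As $X$ need not be compact, $\epsilon$ cannot be evaluated on the constant function. We replace the latter by a compactly supported cohomology class which is concentrated at the fixed points. The tool is the following variant of Quillen's theorem.

\begin{lem}\label{quillen}
Let $Y=G/H$ with $H$ closed. Let $f_A\in S(A)\otimes\CC(Y^A)$, for $A\subset G$, be homogeneous elements of a common degree. Suppose that they are compatible with conjugation, and that $f_{A'}(y)=\res^A_{A'}f_A(y)$ for $A'\subset A$ and $y\in Y^A$. Then there are a power $q$ of $p$ and a class $\eta\in H^*(G,\CC(Y))$ with $\Psi_A(\eta)=f_A^q$ for all $A$.
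\end{lem}

\begin{proof}
For a compact open subgroup $K$ let $\mathcal{F}(K)$ be the non-unital ring of such families, indexed by the $A\subset K$. Consider the maps
$$
H^*(K,\CC(Y))\longrightarrow\mathcal{F}(K)\hookrightarrow\bigoplus_{y\in K\backslash Y}\varprojlim_{A\subset K_y}S(A).
$$
The second lands in the direct sum because the $K$-orbits are open and there are finitely many conjugacy classes of $A$. By Shapiro's lemma the composite is a sum of maps as in \ref{quote}(b). So the kernel of the first map consists of nilpotent elements, and its image contains $f^q$ for all large $q$.

We now glue over the skeleta of $\BB$. For a $G$-complex $\BB'$ put $R(\BB')=\Ext_G^*(C_\bb(\BB'),\CC(Y))$, where $C_\bb$ denotes simplicial chains. This is a ring under the Alexander--Whitney product. Suppose we have a class $\eta'$ on the $(i-1)$-skeleton whose restriction to each vertex lifts $f^q$. For each orbit of $i$-simplices $\sigma$ choose a lift $\eta_\sigma\in H^*(G_\sigma,\CC(Y))$ of $f^q$, enlarging $q$ if necessary. Both classes restrict to the graded-commutative ring
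$$
R(G/G_\sigma\times\partial\sigma)=H^*(G_\sigma,\CC(Y))\otimes H^*(\partial\sigma).
$$
Their difference is nilpotent there, because its restrictions to the vertices of $\sigma$ are. After raising $\eta'$ and the finitely many $\eta_\sigma$ to a common $p$-power they agree. By the Mayer--Vietoris sequence they then come from a class on the $i$-skeleton. In the end we obtain $\eta\in R(\BB)=H^*(G,\CC(Y))$. It has the required property since every $A$ fixes a vertex.
\end{proof}

\begin{prop}\label{cutoff}
There is a power $q_0$ of $p$ with the following properties.
\begin{itemize}
\item[(a)] The image $S'$ of $\Psi_E:H^*(C)\to S(E)$ contains $s^{q_0}$ for all $s\in S(E)$.
\item[(b)] There is an even class $\eta\in H^*(G,\CC(X))$ with $\Psi_E(\eta)=e^{q_0}\chr_W$, and such that $\Psi_A(\eta)=0$ unless $A$ contains a conjugate of $E$.
\end{itemize}
\end{prop}

\begin{proof}
Let $m$ be the largest order of an elementary abelian $p$-subgroup of $G$. For $\chi\in\hat{E}$ and $A\subset C$ put
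$$
P_\chi(A)=\prod_{\psi\in\widehat{AE},\ \psi|_E=\chi}(\psi|_A)^{m/[AE:E]}\in S(A).
$$
These elements have a common degree and are compatible with conjugation by $C$. They are compatible with restriction to $A'\subset A$, because each character of $A'E$ has $[AE:A'E]$ extensions to $AE$. As $P_\chi(E)=\chi^m$, Lemma \ref{quillen} for the group $C$ acting on a point gives (a).

Let $P=\prod_{\chi\neq0}P_\chi$. Then $P(E)=e^m$. If $E\not\subset A$ then $P(A)=0$, since some character of $AE$ is zero on $A$ but not on $E$. For $A\subset G$ and $gC\in X^A$ put $f_A(gC)={}^gP(g^{-1}Ag)$. This vanishes unless $gEg^{-1}\subset A$. There are only finitely many such points $gC$, as they correspond to embeddings $E\to A$, and by Lemma \ref{isol} they are isolated in $X^A$. So $f_A\in S(A)\otimes\CC(X^A)$, and Lemma \ref{quillen} gives (b).
\end{proof}

\subsection{The transfer}

Let $H$ be an auxiliary $p$-adic Lie group, and let $V,V'\in D(G\times H)$. For $\phi\in\Ext^*_{C\times H}(V,V')$ we define $\tr(\phi)\in\Ext_{G\times H}^*(V,V')$ as the composite of graded morphisms
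$$
V\xrightarrow{\ \eta\otimes1\ }\CC(X)\otimes V\xrightarrow{\ \ind(\phi)\ }\CC(X)\otimes V'\xrightarrow{\ \epsilon\otimes1\ }V'.
$$
An even class $c\in H^*(C)$ and an element $z\in\fZ(C)$ both act on $D(C\times H)$, the latter termwise on complexes. The morphisms $\tr(cz_V)$ are natural in $V$, and no signs occur because all degrees are even. So they define
$$
\tau(c,z)\in Z^*(D(G\times H)).
$$
These elements are compatible with pullback along homomorphisms $H'\to H$. For $H=1$ we get an element of $Z^*(D(G))$. For $H=G$ we get an element of $HH^*(G)$ by evaluating at $\CC(G)$. We keep the notation $\tau(c,z)$ for both, and we write $\Tr=\sum_{w\in W}w$.

\begin{lem}\label{formula}
The following hold.
\begin{itemize}
\item[(a)] $\Br_A(\tau(c,z))=0$ unless $A$ contains a conjugate of $E$.
\item[(b)] $\Br_E(\tau(c,z))=e^{q_0}\Tr\big(u\Psi_E(c)\otimes z\big)$.
\item[(c)] $\bBr_A(\tau(c,z))=\pi(\Br_A(\tau(c,z)))$ for all $A$.
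\end{itemize}
\end{lem}

\begin{proof}
We apply $\Psi_{\diag A}$ to the three factors of $\tau(c,z)$ on $V=\CC(G)$, noting that $\CC(X)\otimes V=\CC(X\times G)$. By ($\Psi$1) the first factor gives $\Psi_A(\eta)\otimes1$, whence (a).

For $A=E$ the first factor sends $f\in\CC(C)$ to $e^{q_0}\sum_w\chr_w\otimes f$. By (\ref{fiber}) the second factor commutes with evaluation at each point of $X^E$, and over $w\in W$ it is $\Psi_{\diag E}({}^w(cz))$. This equals ${}^w(\Psi_E(c)\otimes z)$, because the restriction map $\CC(G)\to\CC(C)$ is $C$-equivariant and therefore commutes with $\fZ(C)$. By ($\Psi$2) the third factor sends $\chr_w$ to ${}^wu$. This proves (b).

For (c) take $H=A$, acting trivially on $\X_A$ and by right translation on $\CC(G)$. The inclusion $\X_A\to\CC(G)$ is a morphism in $D(G\times A)$, so it commutes with $\tau(c,z)$. Under $\Psi_{\diag A}$ it becomes pullback along $C_A\to N_A/A$, and the assertion follows.
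\end{proof}

Let $\RR_E$ be the non-unital graded subalgebra of $HH^*(G)\times Z^*(D(G))$ generated by the pairs $(\tau(c,z),\tau(c,z))$. We apply $\Br$ to such pairs through the first component.

\begin{prop}\label{realize}
There is a power $q$ of $p$ such that $(ey)^q\in\Br_E(\RR_E)$ for all $y\in(S(E)\otimes\fZ(C))^W$. For $y=1$ one only needs the generators $\tau(c,1)$.
\end{prop}

\begin{proof}
By Lemma \ref{formula} the ring $\mathfrak{a}=\Br_E(\RR_E)$ is generated by the elements $e^{q_0}\Tr(uy')$ with $y'\in S'\otimes\fZ(C)$. By Proposition \ref{cutoff}(a) it is therefore stable under multiplication by $y^{q_0}$, for every invariant $y$.

Consider the elements $a_s=e^{q_0}\Tr(us)\in S(E)^W$ with $s\in S'$, as functions on $E\otimes\bar{k}$. Let $v$ be a point with $e(v)\neq0$. It lies on no $\F_p$-rational hyperplane, so its stabilizer in $W$ is trivial. The function $u$ has no zero on the orbit of $v$, by Proposition \ref{measure}. The algebra $S'$ separates points, so the evaluation maps at the points of this orbit are linearly independent on $S'$. Hence $a_s(v)\neq0$ for some $s$. By the Nullstellensatz there is a relation $e^m=\sum_jr_ja_{s_j}$ with $r_j\in S(E)^W$. For invariant $y$ we get
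$$
(e^my)^{q_0}=\sum_j(r_jy)^{q_0}a_{s_j}^{q_0}\in\mathfrak{a}.
$$
So we may take any power $q\geq mq_0$ of $p$.
\end{proof}

\section{The graded center up to Frobenius}

Let $\RR\subset HH^*(G)\times Z^*(D(G))$ be the graded subalgebra generated by all the $\RR_E$. In view of Lemma \ref{hoch}, the next result contains parts (1) and (2) of Theorem \ref{introA}.

\begin{thm}\label{main}
Let $G$ be a $p$-adic Lie group of finite type, and let $\cD$ be one of $D^b(G)$, $D^+(G)$, $D(G)$. Then the maps
$$
\fB(G)\overset{\Br}{\longleftarrow}HH^*(G)\longleftarrow\RR\longrightarrow Z^*(\cD)
$$
are uniform $F$-isomorphisms. The resulting isomorphism $Z^*(\cD)_{\text{perf}}\simeq\fB(G)_{\text{perf}}$ is the unique one compatible with the maps to the rings $(S(E)\otimes\fZ(C_E/E))_{\text{perf}}$.
\end{thm}

\begin{proof}
By Lemma \ref{formula}(c) we have $\bBr_E(t')=\pi(\Br_E(t))$ for all $(t,t')\in\RR$ and all $E$. Together with Propositions \ref{BrHH} and \ref{BrZ} and Lemma \ref{modE}, this shows that the three kernels are nilpotent. It also gives the last assertion, once the others are known.

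Let $E_1,\ldots,E_m$ represent the conjugacy classes of elementary abelian $p$-subgroups, listed by non-decreasing order. Suppose $z\in\fB(G)$ is homogeneous and $z_{E_i}=0$ for $i<j$, and put $E=E_j$. By (\ref{defB}) the element $z_E$ restricts to zero on all proper subgroups. So $z_E^p=e_Ey$ by (\ref{divis}), and $y$ is $W_E$-invariant. By Proposition \ref{realize} there is a homogeneous $t\in\RR_E$ with $\Br_E(t)=z_E^q$, for a power $q$ of $p$ depending only on $G$. By Lemma \ref{formula}(a) we have $\Br_{E_i}(t)=0$ for $i<j$. Thus $z^q-\Br(t)$ vanishes at $E_i$ for all $i\leq j$. Starting with an arbitrary $z$ we arrive at zero after $m$ steps. Since Frobenius is additive, $z^{q^m}\in\Br(\RR)$. This settles the first two maps.

Now let $t'\in Z^*(\cD)$ be homogeneous. We may assume its degree is even, since otherwise $t'^2=0$. Suppose $\bBr_{E_i}(t')=0$ for $i<j$, and put $E=E_j$. By Proposition \ref{BrZ} and (\ref{divis}) we have $\bBr_E(t')^p=e_E\bar{y}$ with $\bar{y}$ invariant. By Lemma \ref{modE} and Proposition \ref{realize}, a bounded $p$-power of $\bBr_E(t')$ comes from $\RR_E$. The same induction shows that a bounded $p$-power of $t'$ is congruent to an element of the image of $\RR$ modulo the nilpotent ideal $\bigcap_E\ker(\bBr_E)$. One more bounded $p$-power lies in that image.
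\end{proof}

\begin{cor}\label{strata}
$\Spec\fB(G)$ is the disjoint union, over the conjugacy classes of $E$, of locally closed subsets homeomorphic to $\Spec\big(S(E)[e_E^{-1}]\otimes\fZ(C_E)\big)^{W_E}$. If $k$ is algebraically closed this is also a bijection on $k$-points.
\end{cor}

\begin{proof}
Let $\mathfrak{b}_j\subset\fB(G)$ be the ideal of all $z$ with $z_{E_i}=0$ for $i<j$. Each prime ideal contains $\mathfrak{b}_{j+1}$ but not $\mathfrak{b}_j$, for exactly one $j$. Put $E=E_j$, $e=e_E$ and $R=(S(E)\otimes\fZ(C_E))^{W_E}$. For $y\in R$, Proposition \ref{realize} provides $\beta(y)\in\mathfrak{b}_j$ with $E$-component $(ey)^q$. Let $\beta=\beta(1)$.

If $z\in\mathfrak{b}_j$ then $z_E^p=ey$ for some $y\in R$, and so $z^{2pq}\equiv\beta\cdot\beta(y^2)$ modulo $\mathfrak{b}_{j+1}$. Hence the primes belonging to $j$ are those of $(\fB(G)/\mathfrak{b}_{j+1})[\beta^{-1}]$. This ring embeds in $R[e^{-1}]$, because $z_E=0$ implies $\beta z\in\mathfrak{b}_{j+1}$. The image contains $e^{-q}$ and all $y^q$, so the embedding is a uniform $F$-isomorphism.
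\end{proof}

In degree zero there is no need for Frobenius. The following extends the computation of $Z^0(D^b(G))$ in \cite{SS26} to unbounded complexes, for groups of finite type.

\begin{cor}
The restriction map $Z^0(D(G))\to\fZ(G)$ is surjective with nilpotent kernel.
\end{cor}

\begin{proof}
The termwise action on complexes is a section. The map is $\bBr_1$, and in degree zero $\res^E_1$ is injective. So Proposition \ref{BrZ} shows that its kernel is nilpotent.
\end{proof}

\section{A comparison with the centralizer of a maximal subgroup}

In this section $E$ is a \emph{maximal} elementary abelian $p$-subgroup, and we use the notation of Section \ref{source}. Maximality implies that every $A\subset C$ is contained in $E$, and hence that $X^E=W$.

\begin{defn}
A homogeneous class $\Delta\in H^*(G)$ is a \emph{Dickson class} for $E$ if $\Psi_E(\Delta)$ is a positive power of $e$, and $\Psi_A(\Delta)=0$ for all $A$ not conjugate to $E$.
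\end{defn}

Such classes exist by Lemma \ref{quillen}. By Proposition \ref{nilp}, applied to a point, any two of them have a common power. We fix one.

\begin{thm}\label{green}
There is an $n$ such that, for every $p$-adic Lie group $H$ and all $V,V'\in D(G\times H)$, the kernel and cokernel of
$$
\res:\Ext^*_{G\times H}(V,V')\longrightarrow\Ext^*_{C\times H}(V,V')^W
$$
are annihilated by $\Delta^n$.
\end{thm}

\begin{proof}
For even $c\in H^*(C)$ we have a class $\tr(c)\in H^*(G)$. The projection formula gives $\tr(c\cdot\res\psi)=\tr(c)\psi$. So $\tr(c)$ annihilates the kernel.

By Proposition \ref{nilp} for the group $C$, some power $\Delta^m$ acts as zero on $\CC(X\setminus W)$ in $D(C)$. Indeed $E$ has no fixed points on $X\setminus W$, and $\Psi_A(\Delta)=0$ for $A\subsetneq E$. Hence $\Delta^m\epsilon=\sum_{w\in W}\epsilon_w\circ\ev_w$ in $D(C)$, for certain even classes $\epsilon_w\in H^*(C)$. Put $\eta_w=\ev_w\circ\eta\in H^*(C)$. If $\phi\in\Ext^*_{C\times H}(V,V')$ is $W$-invariant, (\ref{fiber}) gives
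$$
\Delta^m\res(\tr(c\phi))=\Big(\sum_{w\in W}\epsilon_w\cdot{}^wc\cdot\eta_w\Big)\phi=\Delta^m\tr(c)\,\phi.
$$
The second equality is the first one applied to the identity of $k$. So $\Delta^m\tr(c)$ annihilates the cokernel.

The proof of Lemma \ref{formula} shows that $\Psi_E(\tr(c))=e^{q_0}\Tr(u\Psi_E(c))$, and that $\Psi_A(\tr(c))=0$ if $A$ is not conjugate to $E$. By Proposition \ref{realize} with $y=1$, some polynomial without constant term in the classes $\tr(c)$ is a Dickson class. So the ideal generated by the $\tr(c)$ contains a power of $\Delta$.
\end{proof}

The representation $\CC(G)$ is induced from the trivial representation of the diagonal. Hence a class in $H^*(G\times G)$ acts on it through its restriction to the diagonal. In particular the two pullbacks $\Delta_1,\Delta_2$ of $\Delta$ define the same element of $HH^*(G)$, which we again call $\Delta$.

\begin{thm}\label{HC}
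There is an isomorphism of graded algebras $HH^*(G)[\Delta^{-1}]\overset{\sim}{\longrightarrow}\big(HH^*(C)[\Delta^{-1}]\big)^W$.
\end{thm}

\begin{proof}
In this proof we invert $\Delta_1\Delta_2$ in all $\Ext$-groups. Applying Theorem \ref{green} to each factor in turn, we identify the left-hand side with the $W\times W$-invariants in $\Ext^*_{C\times C}(\CC(G),\CC(G))$.

Suppose $A\subset C\times C$ fixes $g\in G$ and $\Psi_A(\Delta_1\Delta_2)\neq0$. Then both projections of $A$ are equal to $E$, so $g\in N$. By Proposition \ref{nilp} a power of $\Delta_1\Delta_2$ acts as zero on $\CC(G\setminus N)$. We may therefore replace $\CC(G)$ by its $N\times N$-equivariant quotient $\CC(N)=\bigoplus_{w\in W}\CC(wC)$.

For even $c\in H^*(C)$, the classes $1\boxtimes c$ and ${}^wc\boxtimes1$ agree on the stabilizer of a point of $wC$, so they act in the same way on $\CC(wC)$. Thus $\Ext^*_{C\times C}(\CC(wC),\CC(w'C))$ is annihilated by all the classes $({}^wc-{}^{w'}c)\boxtimes1$. Now $H^*(C)\to S(E)$ is a uniform $F$-isomorphism, by Propositions \ref{nilp} and \ref{cutoff}(a), and $W$ acts freely on the locus $e\neq0$. So for $w\neq w'$ the ideal generated by the classes ${}^wc-{}^{w'}c$ contains a power of $\Delta$, and the localized $\Ext$-group vanishes.

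We are left with the product over $w$ of the algebras $\Ext^*_{C\times C}(\CC(wC),\CC(wC))$. The group $W\times W$ permutes the factors transitively, and the stabilizer of the factor $w=1$ is the diagonal $W$. This gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introB}]
Take $E=T[p]=X_*(\mathbf{T})\otimes\mu_p$. No root is trivial on $E$, and the Weyl group acts faithfully on $E$. For $\GL_n$ this is clear. For odd $p$ it follows from $\langle\alpha,\alpha^\vee\rangle=2$ and Minkowski's lemma. By the Bruhat decomposition $C_E=T$. So $E$ is maximal and $W_E$ is the Weyl group. Part (2) is now Theorem \ref{green}, and for part (1) it remains to compute $HH^*(T)$.

Write $T\times T=T_1\times T_2$, where $T_1$ is the diagonal and $T_2=T\times1$. Then $T_1$ acts trivially on $\CC(T)$, which is the union of the representations $k[T/U]$ induced from the open subgroups $T_1\times U$. Since $\CC(T)$ is $U$-acyclic,
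$$
\Ext_{T\times T}^*(k[T/U],\CC(T))=H^*(T_1\times U,\CC(T))=H^*(T)\otimes k[T/U].
$$
Here we used that $T$ is the product of a lattice and a compact $p$-adic Lie group, so that $H^*(T,-)$ commutes with direct sums and each $H^i(T)$ is finite-dimensional. The transition maps are the natural surjections. Passing to the limit, we see that the algebra homomorphism $H^*(T)\otimes\widehat{k[T]}\to HH^*(T)$ is bijective.
\end{proof}

\begin{exmp}\label{princ}
In the setting of Theorem \ref{introB}, let $V=\Ind_B^G(\chi)$ for a smooth character $\chi:T\to k^\times$. Since $\chi$ is trivial on pro-$p$ subgroups, $V\simeq\CC(G/B)$ as an $E$-equivariant $\CC(G/B)$-module, and $\Psi_E$ applies to it. The fixed points of $E$ are the $wB$, and restriction to them is a $T$-equivariant map $V\to\bigoplus_w{}^w\chi$. As in Lemma \ref{formula}(b) it follows that, for $(t,t')\in\RR_E$, the matrix $\Psi_E(t'_V)$ is diagonal with entries $(1\otimes{}^w\chi)(\Br_E(t))$. By Proposition \ref{realize}, each $y\in k[T]^W$ thus gives an element of $Z^*(D(G))$ for which this matrix is the scalar $e^q\chi(y)^q$. So the action of the graded center on $V$ determines the $W$-orbit of $\chi$, whereas $\fZ(G)$ only sees $\chi|_{Z(G)}$.
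\end{exmp}

\section{An application to $\GL_n$}

Let $G=\GL_n(\fF)$. Each $C_E$ is the unit group of a semisimple algebra, so by \ref{quote}(d) we have $\fZ(C_E)=\widehat{k[Z_E]}$ with $Z_E=Z(C_E)$. For $A\subset E$ we have $Z_A\subset Z_E$. The map $\br_E$ is the induced inclusion, because left translation by $Z_A$ commutes with restricting functions from $C_A$ to $C_E$.

\subsection{The case where $\fF$ contains the $p^{\text{th}}$ roots of unity}

Let $E=T[p]$ and write $S(E)=k[x_1,\ldots,x_n]$. Let $T_{ij}\subset T$ be the subtorus $t_i=t_j$.

\begin{prop}\label{explicit}
Suppose $\mu_p\subset\fF$. Then $z\mapsto z_E$ identifies $\fB(G)$ with
$$
\big\{z\in(k[x_1,\ldots,x_n]\otimes\widehat{k[T]})^{S_n}:\ z\bmod(x_i-x_j)\text{ has coefficients in }\widehat{k[T_{ij}]}\text{ for all }i\neq j\big\}.
$$
\end{prop}

\begin{proof}
Every $A$ is conjugate to a subgroup of $E$ and the maps $\br_E$ are injective, so $z_E$ determines the family. The condition is necessary, since $A=E\cap T_{ij}$ has $Z_A=T_{ij}$. Conversely, suppose $z$ satisfies the condition and let $A\subset E$. Then $Z_A$ is the intersection of the $T_{ij}$ containing $A$. View elements of $\widehat{k[T]}$ as distributions on $T$. Those supported on a closed subgroup $Z$ form $\widehat{k[Z]}$. Hence the restriction $z_A$ of $z$ to $A$ has coefficients in $\widehat{k[Z_A]}$. If also $gAg^{-1}\subset E$ then $g\in S_nC_A$, and $C_A$ acts trivially on $S(A)\otimes\widehat{k[Z_A]}$. So the $z_A$ extend to an element of $\fB(G)$.
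\end{proof}

\subsection{Galois parameters}

Now $\fF$ is arbitrary and $k$ is algebraically closed. We fix a primitive $p^{\text{th}}$ root of unity $\zeta$ and put $\fF'=\fF(\zeta)$, so that $\omega$ embeds $\Gamma=\operatorname{Gal}(\fF'/\fF)$ in $\F_p^\times$. For $a\in k$ let $\fF_a=\fF$ if $a=0$, and $\fF_a=\fF'$ otherwise.

\begin{proof}[Proof of Theorem \ref{introC}]
By a \emph{datum} we mean a family $(n_a,\theta_a)_{a\in k}$ of integers $n_a\geq0$ with sum $n$, and smooth characters $\theta_a:\fF_a^\times\to k^\times$ which are trivial when $n_a=0$, such that
$$
n_{\omega(\sigma)a}=n_a\quad\text{and}\quad\theta_{\omega(\sigma)a}=\theta_a\circ\sigma^{-1}\qquad\text{for }\sigma\in\Gamma.
$$
We show that both sets in the theorem are in bijection with the set of data.

For a pair $(\rho,\xi)$ we have $\xi\rho(\sigma)=\omega(\sigma)\rho(\sigma)\xi$. So $\rho(\sigma)$ maps the generalized eigenspace for $a$ to the one for $\omega(\sigma)a$, and the former is a representation of $\WW_{\fF_a}$. The dimensions and determinants of these representations form a datum, by local class field theory. Two pairs are equivalent exactly when they have the same datum. Every datum occurs: take the sum, over representatives $a$ of the $\Gamma$-orbits with $n_a>0$, of the representations induced from $\theta_a\oplus1^{\oplus(n_a-1)}$, and let $\xi$ act by $\omega(\sigma)a$ on the $\sigma$-translate of the inducing representation.

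On the other side, a $k$-algebra homomorphism $\widehat{k[Z_E]}\to k$ is the same as a smooth character of $Z_E$. Indeed, let $P\simeq\Z_p^l$ be an open subgroup of $Z_E$, with basis $g_1,\ldots,g_l$. The homomorphism kills the elements $g_i-1$ of the local ring $k[\![P]\!]$, and these generate the kernel of $\widehat{k[Z_E]}\to k[Z_E/P]$. By Theorem \ref{main} and Corollary \ref{strata}, the $k$-points of the spectrum are therefore the conjugacy classes of triples $(E,v,\theta)$. Here $\theta$ is a smooth character of $Z_E$, and $v\in E\otimes k$ satisfies $e_E(v)\neq0$. The last condition says that $\chi\mapsto\chi(v)$ embeds $\hat{E}$ in $k$.

Given such a triple, decompose $\fF'^n=\bigoplus_{\chi\in\hat{E}}V_\chi$, where $g\in E$ acts on $V_\chi$ by $\zeta^{\chi(g)}$. Then $\sigma V_\chi=V_{\omega(\sigma)\chi}$. We put $n_a=\dim V_\chi$ if $a=\chi(v)$, and $n_a=0$ if $a$ is not of this form. The group $Z_E$ consists of the families of nonzero scalars $\lambda_a$, indexed by the $a$ with $n_a>0$, such that $\lambda_{\omega(\sigma)a}=\sigma(\lambda_a)$. So it is the product of the $\fF_a^\times$ over orbit representatives, and $\theta$ amounts to a family $(\theta_a)$ which completes $(n_a)$ to a datum.

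Conversely, since $E$ acts faithfully, the image of $\hat{E}$ in $k$ must be the $\F_p$-span of the $a$ with $n_a>0$. A datum therefore determines the abstract pair $(E,v)$. The $\Gamma$-invariant multiplicities $n_a$ determine a faithful $n$-dimensional representation of $E$ over $\fF$, uniquely up to isomorphism. So each datum comes from exactly one conjugacy class of triples.
\end{proof}

\begin{exmp}
Suppose $[\fF':\fF]=n>1$, as for $\GL_{p-1}(\Q_p)$ with $p$ odd. There are two strata. The closed one consists of the central characters. The open one belongs to $E=\mu_p$, whose centralizer is the elliptic torus $\fF'^\times$. Its points are the $\Gamma$-orbits of pairs $(a,\theta)$ with $a\in k^\times$ and $\theta$ a smooth character of $\fF'^\times$. Such a point determines $\rho=\Ind_{\WW_{\fF'}}^{\WW_\fF}(\theta)$ up to isomorphism. When $\fF'/\fF$ is unramified, every irreducible $n$-dimensional representation of $\WW_\fF$ over $k$ is of this form, and so all of them appear in the spectrum of the graded center.
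\end{exmp}

\end{document}
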